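\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbf G}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tcr}{\tau_{\mathrm{cr}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Cusp universality and propagation of singular behavior\\ for sums of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

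\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of $A+UBU^*$, with $U$ Haar unitary or Haar orthogonal, near points where the limiting density vanishes. When the two subordination points lie off the spectra of $A$ and $B$, we prove that the local statistics are given by the Pearcey process at every cusp and by the Airy process at every inner or outer edge. The limiting spectra of $A$ and $B$ are otherwise arbitrary, and may be purely atomic. We also prove that singular local statistics of $A$ survive the addition of $UBU^*$ as long as an explicit effective variance of $B$ is subcritical. Both results come from a four moment theorem for the spectrum of $B$, which allows us to insert a Gaussian summand of macroscopic size without changing the local statistics.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

We consider the $n\times n$ random matrix
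\begin{equation}\label{eq:X}
X=A+UBU^*,
\end{equation}
where $A=A_n$ and $B=B_n$ are deterministic real diagonal matrices and $U$ is Haar distributed on the orthogonal group ($\beta=1$) or the unitary group ($\beta=2$). After conditioning on the two spectra, this describes the eigenvalues of any sum of two independent random matrices of which one is invariant under conjugation. We write $\av M=\frac1n\Tr M$, and $\mu_M$ for the empirical eigenvalue distribution of $M$. The letter $W$ denotes a GOE or GUE matrix, scaled so that the eigenvalue distribution of $\sqrt t\,W$ tends to the semicircle law $\sigma_t$ of variance $t$.

If $\mu_A\to\mu$ and $\mu_B\to\nu$, then $\mu_X$ tends to the free convolution $\mu\boxplus\nu$, see \cite{AGZ}. We are interested in the local statistics of $X$ at points where the density of $\mu\boxplus\nu$ vanishes.

For Gaussian $B$, several types of behavior are known. A square root edge leads to the Airy process, and a cube root cusp leads to the Pearcey process \cite{BH,TW,CP}. Both limits persist for Wigner-type and weakly correlated matrices \cite{AEKS,EKS,CEKS,EHR}. A different phenomenon was found by Claeys, Kuijlaars, Liechty and Wang \cite{CKLW}. They took $A$ from a unitary ensemble whose density has a singular point, and showed that the limiting kernel at that point is the same for $A+\sqrt\tau\,W$ as for $A$ when $\tau$ is below a critical value. Their proof uses a double integral formula, which depends on the special form of both summands.

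For general $B$ there are neither determinantal formulas nor independent entries. Bao, Erd\H os and Schnelli proved local laws in the bulk and at regular edges \cite{BES1,BES2}, and Che and Landon proved bulk universality \cite{CL}. Airy statistics at an extreme edge were obtained by Ahn \cite{Ahn} and by Ji and Park \cite{JP}, under additional hypotheses on the summands. The recent loop equation approach to universality \cite{BoH,GHW} concerns the sine and Airy processes. To our knowledge, the local statistics of \eqref{eq:X} at cusps and at singular points were not known for general $B$.

We prove cusp and edge universality for \eqref{eq:X} in Theorem \ref{thm:main}, and propagation of singular behavior in Theorem \ref{thm:prop}. The common tool is Theorem \ref{thm:four}.

Throughout, an event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-D})$ for every $D$. We write $\xi\prec\psi$ or $\xi=O_\prec(\psi)$ if, for every $\epsilon>0$, the bound $|\xi|\le n^\epsilon\psi$ holds with overwhelming probability.

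\subsection{Points where the density vanishes}

\begin{assumption}\label{ass:basic}
The norms $\|A\|$ and $\|B\|$ are bounded, $\mu_A\to\mu$ and $\mu_B\to\nu$ weakly, and neither $\mu$ nor $\nu$ is a point mass.
\end{assumption}

Let $G_\mu(z)=\int(z-y)^{-1}d\mu(y)$ and $G_A=G_{\mu_A}$. For each $z\in\C^+$ there is a unique pair $\omega_1(z),\omega_2(z)\in\C^+$ with
\begin{equation}\label{eq:sub}
G_\mu(\omega_1)=G_\nu(\omega_2)=\frac1{\omega_1+\omega_2-z},
\end{equation}
and the common value is $G_{\mu\boxplus\nu}(z)$, see \cite{Biane98,BB}. These subordination functions extend continuously to $\R$ with values in the Riemann sphere, see \cite{BBCF}.

We call $E\in\R$ a \emph{vanishing point} if $g_0=G_{\mu\boxplus\nu}(E+i0)$ exists and is real. Then $p_0=\omega_1(E)$ and $q_0=\omega_2(E)$ belong to $\overline\R=\R\cup\{\infty\}$. We say that $E$ is \emph{detached} if $p_0\notin\supp\mu$ and $q_0\notin\supp\nu$. In that case $G_\mu$ and $G_\nu$ have local inverses sending $g_0$ to $p_0$ and $q_0$, and we put
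\begin{equation}\label{eq:Z}
Z(g)=G_\mu^{-1}(g)+G_\nu^{-1}(g)-\frac1g .
\end{equation}

\begin{proposition}\label{prop:macro}
Suppose Assumption \ref{ass:basic} holds.
\begin{enumerate}[label=(\alph*)]
\item If $E$ is a detached vanishing point, then $Z$ is analytic at $g_0$ and
\begin{equation}\label{eq:order}
Z(g)=E+\kappa(g-g_0)^k+O\big((g-g_0)^{k+1}\big),\qquad \kappa\ne0,\quad k\in\{1,2,3\}.
\end{equation}
If $k=1$, then $\kappa<0$ and $E\notin\supp(\mu\boxplus\nu)$. If $k=2$, then $E$ is a square root edge. If $k=3$, then $\kappa>0$, the density behaves like $\frac{\sqrt3}{2\pi}|(y-E)/\kappa|^{1/3}$ as $y\to E$, and at least one of $\mu,\nu$ has three or more points in its support.
\item Suppose that $\int(w-y)^{-2}d\mu(y)=\infty$ for all $w\in\supp\mu$, and likewise for $\nu$. Then every vanishing point is detached.
\end{enumerate}
\end{proposition}

Part (b) covers finitely supported measures, and densities on finitely many intervals that are bounded below by a multiple of the distance to the endpoints. For densities of Jacobi type, the alternative between square roots and cube roots is due to Moreillon \cite{Mor}. A proof of Proposition \ref{prop:macro} is given in Section \ref{sec:macro}.

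\subsection{Cusp and edge universality}

\begin{assumption}\label{ass:det}
$E$ is a detached vanishing point. For large $n$, a fixed neighborhood of $p_0$ contains no eigenvalue of $A$, and a fixed neighborhood of $q_0$ contains no eigenvalue of $B$.
\end{assumption}

Some condition of this kind is needed, since a single eigenvalue of $A$ at $p_0$ acts as a critical spike. Outliers elsewhere are allowed.

Define $Z_n$ by \eqref{eq:Z} with $\mu_A,\mu_B$ in place of $\mu,\nu$. Then $Z_n\to Z$ uniformly near $g_0$. For $k\in\{2,3\}$, let $g_n$ be the unique zero of $Z_n^{(k-1)}$ near $g_0$, and put $E_n=Z_n(g_n)$. We rescale the eigenvalues $\lambda_i$ of $X$ as
\begin{equation}\label{eq:scaled}
\kappa^{-1/(k+1)}\,n^{k/(k+1)}(\lambda_i-E_n),\qquad i=1,\dots,n,
\end{equation}
using the real cube root if $k=2$.

Recall that the Pearcey process with parameter $\alpha\in\R$ is, for $\beta=2$, the determinantal process with kernel
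\[
\frac1{(2\pi i)^2}\int_\Xi dz\int_{-i\infty}^{i\infty}dw\,
\frac{e^{z^4/4-\alpha z^2/2+xz-w^4/4+\alpha w^2/2-yw}}{w-z},
\]
where $\Xi$ consists of the rays from $\pm\infty e^{i\pi/4}$ to $0$ and from $0$ to $\pm\infty e^{-i\pi/4}$. For $\beta=1$, the Pearcey correlation functions are the cusp limits of the deformed GOE constructed in \cite{CEKS}. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\beta\in\{1,2\}$ and suppose Assumptions \ref{ass:basic} and \ref{ass:det} hold.
\begin{enumerate}[label=(\alph*)]
\item If $k=2$, the point process \eqref{eq:scaled} converges in distribution to the Airy$_\beta$ process.
\item If $k=3$ and
\begin{equation}\label{eq:alpha}
-\sqrt{n/\kappa}\;Z_n'(g_n)\to\alpha\in\R,
\end{equation}
then all correlation functions of \eqref{eq:scaled} converge vaguely to the Pearcey correlation functions with parameter $\alpha$.
\end{enumerate}
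\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:main}.

\begin{remark}
Condition \eqref{eq:alpha} fixes the position in the critical window, where $\mu_A\boxplus\mu_B$ has a gap of length $O(n^{-3/4})$ or a minimum of height $O(n^{-1/4})$. As an example, let $A$ have eigenvalues $\pm1$ with equal multiplicities, and let $\av B=\av{B^3}=0$, $\av{B^2}=1$ and $\av{B^4}\to m_4>1$. At $E=0$ we have $p_0=0$, $q_0=\infty$ and $Z(g)=(m_4-1)g^3+O(g^4)$. Hence the points $(m_4-1)^{-1/4}n^{3/4}\lambda_i$ have Pearcey statistics with $\alpha=0$. For GUE perturbations, where $m_4=2$, this is the model of Br\'ezin and Hikami \cite{BH}.
\end{remark}

\subsection{Propagation of singular behavior}

We next allow one subordination point to enter the support of $\mu$. For fixed $n$, we call $(p,q,x)\in\overline\R\times\overline\R\times\R$ an \emph{admissible triple} if $p\notin\spec A$, $q\notin\spec B$ and
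\begin{equation}\label{eq:adm}
G_A(p)=G_B(q)=:g,\qquad x=p+q-1/g.
\end{equation}
For $g=0$, the last equation means that either $q=\infty$ and $x=p+\av B$, or $p=\infty$ and $x=q+\av A$. The local inverses at $p$ and $q$ again define a function $Z_n$, with $Z_n(g)=x$. We will assume that, for some fixed $c>0$,
\begin{equation}\label{eq:bounded}
\|A\|,\ \|B\|,\ |x|\le1/c,\qquad \dist(q,\spec B)\ge c .
\end{equation}
Let $N_M(y)$ be the number of eigenvalues of $M$ below $y$, with the convention $N_M(\infty)=0$.

\begin{theorem}\label{thm:sep}
Let $(p,q,x)$ be admissible and satisfy \eqref{eq:bounded}. Suppose that
\[
|p|\le1/c,\qquad \dist(p,\spec A)\ge n^{-1/2+c},\qquad Z_n'(g)\le-c .
\]
Then, with overwhelming probability, $N_X(x)=N_A(p)+N_B(q)-n\mathbf 1_{g>0}$.
\end{theorem}

Statements of this type are known as exact separation \cite{BS}, and the absence of eigenvalues in macroscopic gaps is closely related to strong asymptotic freeness \cite{CM,BBCF}. The point here is that the gap may shrink almost to $n^{-1/2}$. At a singular point, consecutive eigenvalues of $A$ are further apart than this, so that they can be followed one by one.

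\begin{assumption}\label{ass:sing}
The matrix $A$ is random and independent of $U$, $\PP(\|A\|\le C)\to1$ for some $C$, and $\mu_A\to\mu$ in probability. There are $x^*\in\R$ and a sequence $\eta_n\to0$ with $\eta_n\ge n^{-1/2+c}$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item The number $\tcr=\big[\int(x^*-y)^{-2}d\mu(y)\big]^{-1}$ is positive. We put $g_0=G_\mu(x^*)$.
\item $\eta_n^{-1}\big(G_A(x^*+i\eta_n)-g_0\big)\to-i/\tcr$ in probability.
\item The eigenvalue process $\xi_n$ of $(A-x^*)/\eta_n$ converges in distribution to a point process $\xi$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:prop}
Let $A$ satisfy Assumption \ref{ass:sing}, and let $B$ be as in Assumption \ref{ass:basic}. Suppose that $G_\nu(q_0)=g_0$ for some $q_0\in\overline\R$ that stays at a positive distance from $\spec B$, where $q_0=\infty$ if $g_0=0$. Using the local inverses near $q_0$, put $R_\nu(g)=G_\nu^{-1}(g)-1/g$ and $R_B(g)=G_B^{-1}(g)-1/g$. Assume that
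\[
\tau:=R_\nu'(g_0)<\tcr,
\]
and let $\xi_n'$ be the eigenvalue process of
\[
\frac{\tcr}{\tcr-\tau}\cdot\frac{X-x^*-R_B(g_0)}{\eta_n}.
\]
Then $(\xi_n,\xi_n')$ converges in distribution to $(\xi,\xi)$.
\end{theorem}

Theorems \ref{thm:sep} and \ref{thm:prop} are proved in Section \ref{sec:sep}.

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item The singular unitary ensembles of \cite{CKLW} satisfy Assumption \ref{ass:sing}, see Appendix \ref{app}. For $\nu=\sigma_\tau$ we have $R_\nu(g)=\tau g$, which gives the threshold, shift and scaling of \cite[Theorem 1.8]{CKLW}. Thus the Painlev\'e-type limits of that paper also survive non-Gaussian perturbations, and the limiting configuration itself is preserved, in addition to its law. Related results are in \cite{CNV} for Gaussian perturbations, and in \cite{LS} for extreme eigenvalues of deformed Wigner matrices.
\item We do not treat the critical case $\tau=\tcr$ with $x^*\in\supp\mu$, nor vanishing points at which both subordination points lie in the supports.
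\end{enumerate}
\end{remark}

\subsection{A four moment theorem}

Given $q\in\overline\R$, let $\phi$ be the rotation of $\overline\R$ with pole $q$, that is,
\begin{equation}\label{eq:phi}
\phi(y)=\frac{\ell(y)}{d(y)},\qquad \ell(y)=c_0y-c_1,\quad d(y)=c_1y+c_0,\quad c_0^2+c_1^2=1,\quad q=-\frac{c_0}{c_1}.
\end{equation}
For $q=\infty$ this is $\phi(y)=y$. Let $\widetilde B$ be a random matrix, real symmetric if $\beta=1$ and Hermitian if $\beta=2$, which is independent of $U$. We say that $\widetilde B$ \emph{matches $m$ moments of $B$ at $q$} if, for some $C$, we have $\|\widetilde B\|\le C$ and $\dist(q,\spec\widetilde B)\ge1/C$ with overwhelming probability, and
\[
\Tr\phi(\widetilde B)^j-\Tr\phi(B)^j=O_\prec(1),\qquad j=1,\dots,m .
\]
We write $\widetilde X=A+U\widetilde BU^*$, $\G(z)=(z-X)^{-1}$ and $\widetilde\G(z)=(z-\widetilde X)^{-1}$.

\begin{theorem}\label{thm:four}
Let $(p,q,x)$ be admissible and satisfy \eqref{eq:bounded}, and let $\widetilde B$ match $m$ moments of $B$ at $q$. Let $n^{-m/(m+1)+c}\le\eta\le n^{-1/2}$, and suppose that
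\begin{equation}\label{eq:input}
\big\langle A^j\big(\widetilde\G(x+i\eta)-(p-A)^{-1}\big)\big\rangle=O_\prec\Big(\frac1{n\eta}\Big),\qquad j=0,1,2 .
\end{equation}
Then, for every real $\varphi\in C_c^\infty(\R)$ and every smooth $\chi$ whose derivatives grow at most polynomially,
\[
\E\,\chi\Big(\Tr\varphi\Big(\frac{X-x}\eta\Big)\Big)-\E\,\chi\Big(\Tr\varphi\Big(\frac{\widetilde X-x}\eta\Big)\Big)\to0 .
\]
\end{theorem}

Four moments suffice at the cusp scale $n^{-3/4}$, and three at the edge scale $n^{-2/3}$. No local law is assumed for $X$, since \eqref{eq:input} concerns only $\widetilde X$. For Theorem \ref{thm:main} we will take $\widetilde B=B'+\sqrt t\,W$ with $t$ independent of $n$. The matrix $A+UB'U^*$ then has a macroscopic gap at the relevant location, and known results on Gaussian perturbations apply to $\widetilde X$.

Theorem \ref{thm:four} is proved in Section \ref{sec:four}. The idea of matching moments with a Gaussian divisible model comes from Tao and Vu \cite{TV}, who work with the moments of independent entries. Transporting a local law along an interpolation is an idea of Knowles and Yin \cite{KY}, and we iterate cutoffs in the manner of \cite{EX}. Integration by parts for \eqref{eq:X} goes back to Pastur and Vasilchuk \cite{PV}, and a Green function comparison for this model, with a small Gaussian summand, appears in \cite{JP}. The change of variables \eqref{eq:phi} is related to Haagerup's treatment of the $R$-transform \cite{Haa}.

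\section{Proof of Proposition \ref{prop:macro}}\label{sec:macro}

Write $G=G_{\mu\boxplus\nu}$ and $h_\mu(w)=w-1/G_\mu(w)$. The function $h_\mu$ is analytic at $\infty$, and $\im h_\mu\le0$ on $\C^+$.

\paragraph{Proof of part (a).}
If $g_0\neq0$, then $p_0$ and $q_0$ are finite. If $g_0=0$, exactly one of them is infinite, because
\[
\omega_1+\omega_2-z=1/G=z-h_\mu(\omega_1)-h_\nu(\omega_2).
\]
The pole in \eqref{eq:Z} then cancels. Thus $Z$ is analytic at $g_0$, and $Z(G(z))=z$ for $z\in\C^+$ near $E$.

Conversely, let $g\in\C^-$ be near $g_0$ with $z=Z(g)\in\C^+$. Then $G_\mu^{-1}(g)$ and $G_\nu^{-1}(g)$ lie in $\C^+$ and solve \eqref{eq:sub}, so $g=G(z)$. Let $k\ge1$ be the order of the zero of $Z-E$ at $g_0$. It follows that exactly one of the $k$ solutions of $Z(g)=E+i\epsilon$ near $g_0$ lies in $\C^-$. Hence exactly one $k$th root of $i/\kappa$ lies in $\C^-$. This leaves $k=1$ with $\kappa<0$, $k=2$, and $k=3$ with $\kappa>0$. The statements on the density follow by inverting \eqref{eq:order}.

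If $\mu$ and $\nu$ are both supported on two points, then $h_\mu$ and $h_\nu$ are M\"obius maps. Each solution of $Z(g)=z\in\C^+$ gives a fixed point $G_\mu^{-1}(g)$ of $w\mapsto z-h_\nu(z-h_\mu(w))$. This M\"obius map sends $\C^+$ into $\{\im w\ge\im z\}$, so it is not the identity. Therefore $k\le2$.

\paragraph{Proof of part (b).}
Let $I_1=\int|\omega_1-y|^{-2}d\mu$ and $I_2=\int|\omega_2-y|^{-2}d\nu$. Taking imaginary parts in \eqref{eq:sub} gives $1/I_1+1/I_2\ge1/|G|^2$, that is,
\[
\frac1{I_1}\ge\frac{I_2-|G|^2}{|G|^2I_2},\qquad\text{where}\quad
I_2-|G|^2=\frac12\iint\frac{|y-y'|^2\,d\nu(y)\,d\nu(y')}{|\omega_2-y|^2|\omega_2-y'|^2}.
\]
Let $z=E+i\epsilon$ with $\epsilon\to0$. If $p_0\in\supp\mu$, then $I_1\to\infty$ by Fatou's lemma. If $q_0=\infty$, the lower bound for $1/I_1$ tends to the variance of $\nu$. If $q_0$ is finite, then $I_2-|G|^2$ is bounded below and $G$ is bounded, so the lower bound again stays positive. Both cases are contradictory. The same argument shows that $q_0\notin\supp\nu$. \qed

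\section{Proof of Theorem \ref{thm:four}}\label{sec:four}

We absorb the eigenvectors of $\widetilde B$ into $U$ and conjugate by $U$. In this section, therefore, $B$ and $\widetilde B$ are diagonal and $A$ stands for the rotated matrix $U^*AU$. All spectral parameters are nonreal and bounded.

\subsection{A change of variables}

Put $b=\phi(B)$, $\tilde b=\phi(\widetilde B)$ and $a(z)=\phi(z-A)$. For some constant $L$ we have $\|b\|\le L$ and, with overwhelming probability, $\|\tilde b\|\le L$. Define
\[
T(z)=(a(z)-b)^{-1},\qquad S(z)=\frac1nT(z),\qquad
\Psi(z)^2=\sum_{e=0}^2\big|\Tr S(z)b^e\big|^2+\Tr S(z)S(\bar z).
\]
Since $\im\phi(w)=\im w/|d(w)|^2$, these definitions make sense for every real diagonal $b$, and $\|T(z)\|\le C/|\im z|$. We have $S(z)^*=S(\bar z)$, and $S(z)$ is symmetric if $\beta=1$.

Write $d_A=d(z-A)$ and $\ell_A=\ell(z-A)$. From \eqref{eq:phi} we get $\ell_Ad(B)-d_A\ell(B)=z-X$, so that $T=d(B)\G d_A$. Moreover $d_A-d(B)=c_1(z-X)$, $\ell_A-\ell(B)=c_0(z-X)$ and $1/d=c_0-c_1\phi$. These relations give
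\begin{gather}
T=d_A\G d_A-c_1d_A,\qquad bT=\ell_A\G d_A-c_0d_A,\qquad bTb=\ell_A\G\ell_A-c_0\ell_A-b,\label{eq:TG}\\
\G=(c_0-c_1b)T(c_0-c_1b)-c_1(c_0-c_1b).\label{eq:GT}
\end{gather}
Let $\widetilde\Psi$ be defined as $\Psi$, with $\tilde b$ in place of $b$.

\begin{lemma}\label{lem:Psi}
If $(p,q,x)$ is admissible and satisfies \eqref{eq:bounded}, then
\[
\widetilde\Psi(z)\le C\Big(|z-x|+|\av{\tilde b-b}|+\max_{j\le2}\big|\av{A^j(\widetilde\G(z)-(p-A)^{-1})}\big|
+n^{-1/2}\big(1+\av{|\widetilde\G(z)|^2}\big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
The last term bounds the Hilbert--Schmidt norm of $S$, by \eqref{eq:TG}. The numbers $\av{A^j(p-A)^{-1}}$ are bounded, because $g$ is. It therefore suffices to show that the normalized traces of the three right-hand sides in \eqref{eq:TG} vanish when $z=x$ and $\G$ is replaced by $(p-A)^{-1}$.

Let $p$ be finite and put $h=x-p$. Then $d_A=d(h)+c_1(p-A)$ and $\ell_A=\ell(h)+c_0(p-A)$, so the three traces are
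\[
d(h)\big(d(h)g+c_1\big),\qquad \ell(h)\big(d(h)g+c_1\big),\qquad \ell(h)\big(\ell(h)g+c_0\big)-\av b .
\]
By \eqref{eq:adm} we have $g=1/(q-h)$. Hence $d(h)g+c_1=0$, and the third trace is $\phi(h)-\av{\phi(B)}$. For finite $q$ this vanishes because $\phi(y)$ is an affine function of $1/(q-y)$. For $q=\infty$ it vanishes because $h=\av B$.

If $p=\infty$, then $(p-A)^{-1}=0$, $\av{d_A}=d(q)=0$ and $\av{\ell_A}=-1/c_1$. Also $\av b=c_0/c_1$, since $G_B(q)=0$. Again the three traces vanish.
\end{proof}

\subsection{An interpolating path}

\begin{lemma}\label{lem:path}
Let $b,\tilde b$ be real diagonal matrices of norm at most $L$. There is a piecewise smooth path $(b_s)_{0\le s\le1}$ of such matrices, with $b_0=\tilde b$ and $b_1=b$, such that
\[
\int_0^1\Tr|\dot b_s|\,ds\le Cn,\qquad
\int_0^1\Big|\frac d{ds}\Tr b_s^j\Big|\,ds\le\big|\Tr b^j-\Tr\tilde b^j\big|+C,\qquad j=1,\dots,m.
\]
The constant $C$ depends only on $L$ and $m$.
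\end{lemma}

\begin{proof}
Let $\gamma(y)=(y,\dots,y^m)$, and fix distinct points $y_1,\dots,y_m\in(-L,L)$. The map $\Gamma(y')=\sum_j\gamma(y_j')$ has a smooth inverse near $\Gamma(y)$, since its Jacobian is a multiple of a Vandermonde determinant.

Set aside $m$ groups of $r$ diagonal entries each, where $r$ is a large constant. In a first stage, move the entries of the $j$th group linearly to $y_j$. In a last stage, move them from $y_j$ to their values in $b$. These two stages contribute $O(r)$ to the integrals.

For each of the $n'=n-mr$ other entries, put $v_i=\gamma(b_{ii})-\gamma(\tilde b_{ii})$, and let $\bar v$ be the mean of the $v_i$. The Steinitz lemma \cite{GS} states that vectors of norm at most $1$ in $\R^m$ with sum zero can be ordered so that all partial sums have norm at most $m$. Order the entries so that the partial sums of $v_i-\bar v$ are bounded, and move the $i$th one linearly to its final value during the time interval $[i-1,i]$. At time $s$ these entries have changed the vector of power sums by $s\bar v+\varepsilon(s)$. Here $\varepsilon(0)=\varepsilon(n')=0$, and $\varepsilon$ and $\dot\varepsilon$ are bounded independently of $r$.

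For $r$ large we may, at the same time, place the $m$ groups at $\Gamma^{-1}(\Gamma(y)-\varepsilon(s)/r)$. The power sums then move linearly during the middle stage, by the total amount $n'\bar v$. Rescaling time completes the proof.
\end{proof}

From now on $T_s$ and $\Psi_s$ refer to $b_s$, so that $\Psi_0=\widetilde\Psi$. Given a parameter $n^{-1/2}\le\psi\le n^{-c'}$, with $c'>0$ fixed, we put
\[
\Lambda(s)=\sum_{j=1}^m\psi^j\Big|\frac d{ds}\Tr b_s^j\Big|+\psi^{m+1}\Tr|\dot b_s| .
\]
If $\widetilde B$ matches $m$ moments of $B$, then Lemma \ref{lem:path} gives
\begin{equation}\label{eq:delta}
\delta:=\int_0^1\Lambda(s)\,ds\prec\psi+n\psi^{m+1}.
\end{equation}

\subsection{The expansion}

We condition on $\widetilde B$, fix $s$, and write $b=b_s$ and $f=\dot b_s$. Let $\mathcal Z$ be a compact subset of $\C\setminus\R$ that is invariant under conjugation. A \emph{word} of degree $l\ge1$ is a product
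\[
w=S(z_1)b^{e_1}S(z_2)\cdots b^{e_{l-1}}S(z_l),\qquad z_i\in\mathcal Z,\quad e_i\in\{0,1,2\}.
\]
A \emph{loop} is a trace $\Tr(wb^e)$ with $e\in\{0,1,2\}$. A \emph{marked loop} of \emph{index} $e\ge0$ is a trace $\Tr(wb^ef)$. With $\Theta=1+\psi^{-1}\sup_{\mathcal Z}\Psi_s$, loops and marked loops satisfy
\begin{equation}\label{eq:loops}
|\Tr(wb^e)|\le C(\Theta\psi)^l,\qquad |\Tr(wb^ef)|\le C(\Theta\psi)^l\Tr|f| .
\end{equation}
For loops of degree one this is the definition of $\Psi$, and in the other cases it follows from $\|S\|_{\rm HS}\le\Psi$.

An \emph{observable} is a real random variable $Q$ which equals $\psi^{-u}$ times a linear combination of products of loops of total degree $u$, where $u\in\{1,2\}$. The coefficients do not depend on $s$ and have bounded absolute sum. We also allow integrals over the $z_i$ against measures of bounded total variation.

\begin{lemma}\label{lem:exp}
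There is an integer $r$, depending only on $m$ and $c'$, such that for every observable $Q$ and every smooth $\chi$,
\[
\Big|\frac d{ds}\E\chi(Q)\Big|\le C\Lambda(s)\,\E\Big[\Theta^r\sum_{i=1}^r|\chi^{(i)}(Q)|\Big].
\]
\end{lemma}

\begin{proof}
We suppress the integrals over the $z_i$. A \emph{term} is an expression
\[
\mathcal T=\mathcal C\,\Tr(wb^ef),\qquad \mathcal C=\chi^{(i)}(Q)\,\psi^{-u}n^{-v}\times(\text{a product of loops}),
\]
with $i\ge1$ and $u,v\ge0$. Its index is $e$, and its \emph{weight} is the total number of letters $S$ plus $2v-u$.

We have $\dot S=nSfS$. Hence $\frac d{ds}\chi(Q)$ is $n$ times a bounded linear combination of terms. Differentiating a letter $S$ gives weight $1$ and index $0$. Differentiating a letter $b$ gives weight $2$ and index at most $1$. In both cases
\begin{equation}\label{eq:invariant}
\text{weight}\ge\text{index}+1.
\end{equation}

Let $\partial_\Omega$ be the derivative in the direction $A\mapsto e^{\epsilon\Omega}Ae^{-\epsilon\Omega}$, extended complex linearly in $\Omega$. Invariance of Haar measure gives $\E\,\partial_\Omega F=0$ for smooth $F$. From $\partial_\Omega T=-T[\Omega,a]T$ and $a=T^{-1}+b$ we obtain
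\begin{equation}\label{eq:riccati}
\partial_\Omega S=\Omega S-S\Omega+n\,Sb\Omega S-n\,S\Omega bS .
\end{equation}
Put $\theta=2-\beta$ and $\Omega_{ij}=\mathbf e_i\mathbf e_j^{\mathsf T}-\theta\,\mathbf e_j\mathbf e_i^{\mathsf T}$. For all matrices $P,P'$,
\begin{equation}\label{eq:contract}
\begin{split}
\sum_{i,j}(P\Omega_{ij}P')_{ij}&=\Tr P\,\Tr P'-\theta\Tr(P^{\mathsf T}P'),\\
\sum_{i,j}\Tr(P\Omega_{ij})P'_{ij}&=\Tr(PP')-\theta\Tr(P^{\mathsf T}P').
\end{split}
\end{equation}
We expand the identity
\[
\frac1n\sum_{i,j}\E\,\partial_{\Omega_{ij}}\big(\mathcal C\,wb^ef\big)_{ij}=0
\]
by means of \eqref{eq:riccati} and \eqref{eq:contract}. The first line of \eqref{eq:contract} is used when the derivative falls on $w$, and the second when it falls on a loop. A derivative of $\chi^{(i)}(Q)$ amounts to raising $i$, inserting a factor $Q$, which has weight zero, and differentiating a loop of that factor.

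Two contributions of the form $\Tr P\Tr P'$ are special. The summand $\Omega S$ at the first letter of $w$ has $P=1$ and gives $\mathcal T$. The summand $-S\Omega$ at the last letter has $P'=b^ef$ and gives $-\mathcal C\,\av{b^ef}\Tr w$.

Every other contribution is again a term, up to sign. Indeed, each of its traces contains a letter $S$, the matrices $b$ and $f$ commute, and for $\beta=1$ transposition just reverses a word. Every new junction inside a trace has on one side either the first letter $S$ of $w$ or the factor $b^ef$. So exponents of $b$ can add up only next to $f$, and all other exponents remain at most $2$. There are two kinds of such terms.
\begin{itemize}
\item The first two summands of \eqref{eq:riccati} keep the number of letters $S$ and leave the factor $1/n$. The weight increases by $2$ and the index by at most $2$.
\item The last two summands cancel the factor $1/n$ and add one letter $S$. The weight increases by $1$ and the index by at most $1$.
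\end{itemize}
We conclude that
\begin{equation}\label{eq:step}
\E\mathcal T=\av{b^ef}\,\E[\mathcal C\Tr w]+\sum\pm\E\mathcal T',
\end{equation}
where the $\mathcal T'$ have larger weight than $\mathcal T$ and still satisfy \eqref{eq:invariant}.

We iterate \eqref{eq:step} until all remaining terms have weight at least $m+1+1/c'$. This takes a bounded number of steps. We then use \eqref{eq:loops} and $1/n\le\psi^2$, and recall the overall factor $n$. Apart from a factor $C\E[\Theta^r|\chi^{(i)}(Q)|]$, each remaining term contributes at most $\psi^{m+1}\Tr|f|$. By \eqref{eq:invariant}, each first summand in \eqref{eq:step} contributes at most $\psi^{e+1}|\Tr b^ef|$, apart from the same factor. For $e<m$ we use $(e+1)\Tr b^ef=\frac d{ds}\Tr b_s^{e+1}$, and for $e\ge m$ we use $|\Tr b^ef|\le C\Tr|f|$. In all cases the result is at most $C\Lambda(s)$.
\end{proof}

\begin{corollary}\label{cor:transfer}
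Let $\widetilde B$ match $m$ moments of $B$ at $q$. Let $\psi\ge n^{-1/2}$, $n\psi^{m+1}\le n^{-c}$ and $|\im z|\ge n^{-2}$. If $\widetilde\Psi(z)\prec\psi$, then $\sup_s\Psi_s(z)\prec\psi$.
\end{corollary}

\begin{proof}
Replace $\psi$ by $n^\epsilon\psi$ with $\epsilon$ small. Then $\Psi_0(z)<\psi$ with overwhelming probability. By \eqref{eq:delta} we may restrict to values of $\widetilde B$ for which $\delta\le n^{-c''}$ with some $c''>0$, and we condition on such a value.

Apply Lemma \ref{lem:exp} with $\mathcal Z=\{z,\bar z\}$ and $Q=\Psi_s(z)^2/\psi^2$. Take $\chi$ nondecreasing, equal to $0$ on $(-\infty,4^j]$ and to $1$ on $[4^{j+1},\infty)$. Its derivatives vanish unless $2^j\psi\le\Psi_s(z)\le2^{j+1}\psi$, and on that event $\Theta$ is bounded. Hence the numbers $\pi_j=\sup_s\PP(\Psi_s(z)\ge2^j\psi)$ satisfy
\[
\pi_{j+1}\le\PP(\Psi_0(z)\ge\psi)+C_j\delta\,\pi_j .
\]
By induction, $\pi_j\le C_j'\big(\PP(\Psi_0(z)\ge\psi)+\delta^j\big)$ for every fixed $j$. The path has length $O(n)$ and $\|T_s\|\le Cn^2$, so it suffices to control $\Psi_s(z)$ on a grid of polynomial size. We take a union bound, average over $\widetilde B$, and choose $j$ large.
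\end{proof}

\subsection{Conclusion of the proof}

We first note a deterministic estimate. Let $z,z_0\in\C^+$ satisfy $|z-z_0|\le C\im z_0$ and $\im z\ge n^{-\epsilon}\im z_0$. Then $|z_0-\lambda|\le Cn^\epsilon|z-\lambda|$ for all real $\lambda$. Therefore, for $\|D\|\le1$,
\begin{equation}\label{eq:move}
\big|\av{D(\widetilde\G(z)-\widetilde\G(z_0))}\big|\le Cn^\epsilon\big|\im\av{\widetilde\G(z_0)}\big|,\qquad
\av{|\widetilde\G(z)|^2}\le Cn^{2\epsilon}\frac{|\im\av{\widetilde\G(z_0)}|}{\im z_0}.
\end{equation}

Now put $\psi=1/(n\eta)$. Then $\eta\le n^{-1/2}\le\psi$ and $n\psi^{m+1}\le n^{-c(m+1)}$. Let $\varphi^{\C}$ be a compactly supported almost analytic extension of $\varphi$ that commutes with complex conjugation. Define the observable
\[
Q_s=-\frac1{\pi\psi}\int_{|\im\zeta|\ge n^{-\epsilon}}\bar\partial\varphi^{\C}(\zeta)\,
\Tr\big(S_s(x+\eta\zeta)(c_0-c_1b_s)^2\big)\,d^2\zeta .
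\]
We have $\int\bar\partial\varphi^{\C}=0$ and $\bar\partial\varphi^{\C}=O(|\im\zeta|^N)$ for all $N$. By \eqref{eq:GT} and the Helffer--Sj\"ostrand formula, $Q_1$ and $Q_0$ equal $\Tr\varphi((X-x)/\eta)$ and $\Tr\varphi((\widetilde X-x)/\eta)$, up to errors $O(n^{-D})$ for every $D$.

Let $\mathcal Z$ be the set of points $x+\eta\zeta$ with $\zeta\in\supp\varphi^{\C}$ and $|\im\zeta|\ge n^{-\epsilon}$. By \eqref{eq:input}, \eqref{eq:move} and Lemma \ref{lem:Psi}, we have $\widetilde\Psi\prec n^\epsilon\psi$ on $\mathcal Z$. For small $\epsilon$, Corollary \ref{cor:transfer} and a grid in $z$ give $\Theta\prec n^\epsilon$ uniformly in $s$. Also $|Q_s|\le C\Theta$, and $\Theta\le n^C$ deterministically. Lemma \ref{lem:exp} and \eqref{eq:delta} now yield
\[
|\E\chi(Q_1)-\E\chi(Q_0)|\le n^{C\epsilon}\big(\psi+n\psi^{m+1}\big)
\]
for large $n$, with $C$ independent of $\epsilon$. Here we have discarded the exceptional values of $\widetilde B$, which is allowed because the two linear statistics are $O(n)$. Choosing $\epsilon$ small proves Theorem \ref{thm:four}. \qed

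\section{Proofs of Theorem \ref{thm:sep} and Theorem \ref{thm:prop}}\label{sec:sep}

We use two standard facts on Gaussian matrices, see \cite{AGZ,PS}. First, $\|W\|\le2+\epsilon$ with overwhelming probability. Second, for bounded deterministic $Y$, bounded $t$, and $F$ in a bounded subset of $C_c^\infty(\R)$,
\begin{equation}\label{eq:global}
\Tr F(Y+\sqrt t\,W)=n\int F\,d(\mu_Y\boxplus\sigma_t)+O_\prec(1).
\end{equation}
This combines Gaussian concentration with the bound $O(n^{-1}|\im z|^{-C})$ for the error in the expected Cauchy transform.

\subsection{The Gaussian case}

We follow a random characteristic, as in \cite{vSW}, but on the real line.

\begin{lemma}\label{lem:gauss}
Let $\|A\|,|p|\le1/c$, $\dist(p,\spec A)\ge n^{-1/2+c}$ and $0\le\tau\le\av{(p-A)^{-2}}^{-1}-c$. Put $y=p+\tau G_A(p)$ and $H=A+\sqrt\tau\,W$, and let $D$ be deterministic with $\|D\|\le1$. Then, with overwhelming probability, $N_H(y)=N_A(p)$, and for all $|z-y|\le n^{-1/2}$,
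\[
\av{|z-H|^{-2}}\le C,\qquad \big|\av{D((z-H)^{-1}-(p-A)^{-1})}\big|\le Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $W_s$ be the matrix Brownian motion with $W_1$ distributed as $W$. Put $\G_s=(y_s-A-W_s)^{-1}$, where $y_s$ solves $\dot y_s=\av{\G_s}$ with $y_0=p$. With $\theta=2-\beta$, It\^o's formula gives
\begin{gather}
d\G=\G\,dW\,\G+\frac\theta n\G^3\,ds,\label{eq:ito}\\
d\Tr\G^l=l\Tr(\G^{l+1}dW)+\frac l{2n}\Big(\sum_{i=2}^l\Tr\G^i\,\Tr\G^{l+2-i}+\theta(l+1)\Tr\G^{l+2}\Big)ds.\label{eq:ito2}
\end{gather}
Let $u_j=n^{-j}\Tr\G^{2j}$. Let $s_*$ be the first time at which $\|\G\|^2=n^{1-c}$, or $u_1=2/c$, or $s=\tau$. Note that $\tau$ is bounded.

Before $s_*$, equation \eqref{eq:ito2} reads $du_1=(u_1^2+O(n^{-c}))ds+dM$, where the martingale $M$ has quadratic variation $O(n^{-2c})$. By Gronwall's lemma, with overwhelming probability,
\[
u_1(s)=\frac1{u_1(0)^{-1}-s}+o(1)\le\frac1c+o(1),\qquad s\le s_* .
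\]
H\"older's inequality gives $|\Tr\G^i\Tr\G^{2j+2-i}|\le\Tr\G^2\Tr\G^{2j}$ for $2\le i\le2j$. So the drift of $u_j$ is at most $C_ju_j$, and $\E u_j(s_*)\le C_j'u_j(0)=O(n^{-2c(j-1)})$. If $\|\G_{s_*}\|^2=n^{1-c}$, then $u_j(s_*)\ge n^{-cj}$, which has probability $O(n^{-c(j-2)})$. Hence $s_*=\tau$ with overwhelming probability. In particular, no eigenvalue crosses $y_s$.

By \eqref{eq:ito}, up to time $s_*$ the process $\av{D\G_s}$ has quadratic variation $O(n^{-1-c})$ and drift $O(n^{-(1+c)/2})$. It therefore moves by $O_\prec(n^{-(1+c)/2})$. Taking $D=1$ gives $y_\tau-y=O_\prec(n^{-(1+c)/2})$. Since $y_\tau$ is at distance at least $n^{-(1-c)/2}$ from the spectrum of $A+W_\tau$, and $u_1(\tau)\le2/c$, the lemma follows from the resolvent identity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sep}}

Let $R_B=G_B^{-1}-1/g$ be defined by the local inverse at $q$. Put $\tau=R_B'(g)$ and $r=x-p-\tau g$. Then $Z_n'(g)=\tau-\av{(p-A)^{-2}}^{-1}$. We claim that $\widetilde B=r+\sqrt\tau\,W$ matches two moments of $B$ at $q$.

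If $q=\infty$, then $r$ and $\tau$ are the mean and variance of $\mu_B$, and the claim follows from \eqref{eq:global}. If $q$ is finite, then
\[
\tau g^2=1-\frac{g^2}{\av{(q-B)^{-2}}}\in[0,1-c']
\]
for some $c'>0$. The upper bound is clear for large $|q|$, and for bounded $q$ it holds because $1/g=p+q-x$ is bounded. Thus $q=r+\tau g+1/g$ lies outside the support of the limiting law of $\widetilde B$, at distance $(1-\sqrt\tau|g|)^2/|g|$, which is bounded below. The Cauchy transform of that law has the same value and derivative at $q$ as $G_B$. The claim again follows from \eqref{eq:global}. We also see that $N_{\widetilde B}(q)=n\mathbf 1_{g>0}$ with overwhelming probability.

We return to the notation of Section \ref{sec:four}, with $z=x+in^{-2}$. Lemmas \ref{lem:gauss} and \ref{lem:Psi} give $\widetilde\Psi(z)\prec n^{-1/2}$, and $N_{\widetilde X}(x)=N_A(p)$ with overwhelming probability. By Corollary \ref{cor:transfer} with $m=2$ and $\psi=n^{-1/2}$, we have $\|T_s(z)\|\le n^{2/3}$ for all $s$, with overwhelming probability. The matrix
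\[
\ell_A-b_sd_A=(a-b_s)d_A
\]
has inverse $(c_0-c_1b_s)T_s-c_1$ and is uniformly Lipschitz in $z$. So it is also invertible at the real point $x$, for every $s$.

If $q=\infty$, this matrix is $\pm(x-A-b_s)$, and we obtain $N_X(x)=N_{\widetilde X}(x)$. If $q$ is finite, put $M_s=c_1(c_0-c_1b_s)$, so that $M_1=(B-q)^{-1}$ and $M_0=(\widetilde B-q)^{-1}$. At the point $x$ we have $c_1(\ell_A-b_sd_A)=M_s(x-q-A)-1$. Hence the Hermitian matrix
\[
\begin{pmatrix}x-q-A&1\\1&M_s\end{pmatrix}
\]
is invertible for all $s$, and its number of positive eigenvalues is constant. Taking the Schur complement of the lower right block at $s=1$ and at $s=0$ gives
\[
N_X(x)+n-N_B(q)=N_{\widetilde X}(x)+n-N_{\widetilde B}(q).
\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:prop}}

By Skorokhod's representation theorem and conditioning, we may suppose that $A$ and $\xi$ are deterministic. Let $u\in\R$ be different from all points of $\xi$. Put $p=x^*+u\eta_n$ and $z_n=x^*+i\eta_n$. Then $\dist(p,\spec A)/\eta_n$ is bounded below.

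The measures $|z_n-y|^{-2}d\mu_A(y)$ converge to $(x^*-y)^{-2}d\mu(y)$ away from $x^*$. By Assumption \ref{ass:sing}(b) their total masses converge too, so no mass concentrates at $x^*$. The ratio $(\bar z_n-y)/(p-y)$ is bounded on $\spec A$ and tends to $1$ away from $x^*$. Therefore
\[
\av{(p-A)^{-2}}\to\frac1{\tcr},\qquad
\frac{G_A(z_n)-G_A(p)}{p-z_n}=\av{(p-A)^{-1}(z_n-A)^{-1}}\to\frac1{\tcr}.
\]
In particular $g:=G_A(p)=g_0-u\eta_n/\tcr+o(\eta_n)$. Put $q=G_B^{-1}(g)$ and
\[
x=p+R_B(g)=x^*+R_B(g_0)+\Big(1-\frac\tau{\tcr}\Big)u\eta_n+o(\eta_n).
\]
The triple $(p,q,x)$ is admissible and $Z_n'(g)\to\tau-\tcr<0$, so Theorem \ref{thm:sep} applies. For large $n$, the number $N_B(q)-n\mathbf 1_{g>0}$ is the same for any two fixed values of $u$. Hence, for $u<v$ outside $\xi$, with overwhelming probability $\xi_n'$ has exactly $\xi_n([u,v))$ points in an interval $[u+o(1),v+o(1))$. It follows that $\xi_n'\to\xi$ vaguely in probability. \qed

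\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For $k\in\{2,3\}$ we write $\eta=n^{-k/(k+1)}$ and $\psi=1/(n\eta)=\eta^{1/k}$.

\subsection{Preliminaries: Gaussian perturbations}

We need the following special case of known results. Part (a) is the edge universality theorem of \cite{AEKS} for $k=2$. For $k=3$ it is the cusp universality theorem of \cite{EKS} ($\beta=2$) and \cite{CEKS} ($\beta=1$). Part (b) is the averaged local law of \cite{EKS}, which holds in both symmetry classes.

\begin{theorem}[\cite{AEKS,EKS,CEKS}]\label{thm:known}
Fix $t>0$. Let $Y=Y_n$ be deterministic and bounded in norm, with no eigenvalue in a fixed neighborhood of $\zeta_0\in\R$, and let $G_Y(\zeta_0)\to g_0$. Suppose that $\widehat Z_n(g)=G_Y^{-1}(g)+tg$ converges uniformly near $g_0$ to a function of the form \eqref{eq:order}, with $k=2$, or with $k=3$ and $\kappa>0$. Define $\hat g_n$ and $\widehat E_n$ from $\widehat Z_n$ as $g_n$ and $E_n$ were defined from $Z_n$. If $k=3$, assume \eqref{eq:alpha} for $\widehat Z_n$ and $\hat g_n$.
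\begin{enumerate}[label=(\alph*)]
\item The conclusions of Theorem \ref{thm:main} hold for $Y+\sqrt t\,W$, with $\widehat E_n$ in place of $E_n$.
\item Let $\widehat G$ be the Cauchy transform of $\mu_Y\boxplus\sigma_t$. If $\im z=n^\epsilon\eta$ with $\epsilon>0$ small, $|z-\widehat E_n|\le2\im z$, and $D$ is deterministic with $\|D\|\le1$, then
\[
\big\langle D\big((z-Y-\sqrt t\,W)^{-1}-(z-t\widehat G(z)-Y)^{-1}\big)\big\rangle=O_\prec\Big(\frac1{n\im z}\Big).
\]
\end{enumerate}
\end{theorem}

The cited papers state their hypotheses in terms of the density, so we give the translation. For $z\in\C^+$ near $E$, the equation $\widehat Z_n(g)=z$ has $k$ roots near $g_0$, none of them real. The number of roots in $\C^-$ is therefore independent of $z$, and comparison with the limit shows that it is one. By uniqueness of subordination \cite{Biane97}, this root is $\widehat G(z)$. Thus $z-t\widehat G(z)$ stays near $\zeta_0$, which is the required boundedness of the solution of the Dyson equation. Taylor expansion of $\widehat Z_n$ also gives
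\begin{equation}\label{eq:root}
|\widehat G(z)-\hat g_n|\le C\big(|z-\widehat E_n|^{1/k}+\psi\big).
\end{equation}
For $k=2$, the point $\widehat E_n$ is a square root edge next to a gap whose length is bounded below. For $k=3$, put $\epsilon_n=\widehat Z_n'(\hat g_n)$. If $\epsilon_n<0$, the density has a gap of length $\Delta\sim\frac43|\epsilon_n|^{3/2}(3\kappa)^{-1/2}$. If $\epsilon_n\ge0$, it has a minimum of height $\rho\sim\frac1\pi(\epsilon_n/\kappa)^{1/2}$. In both cases the center is $\widehat E_n+o(\eta)$, and the slope parameter of \cite{EKS} is $\gamma=\kappa^{-1/4}+o(1)$. The Pearcey parameter of \cite{EKS} is $3(\gamma\Delta/4)^{2/3}\sqrt n$ in the first case and $-(\pi\rho/\gamma)^2\sqrt n$ in the second, and both expressions agree with \eqref{eq:alpha}.

\subsection{The resolvent in a gap}

\begin{lemma}\label{lem:gap}
Suppose Assumptions \ref{ass:basic} and \ref{ass:det} hold with $k=1$. Put $p(z)=G_A^{-1}(Z_n^{-1}(z))$. There is a disc $\mathcal D$ centered at $E$ which, with overwhelming probability, contains no eigenvalue of $X$, and
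\[
\sup_{z\in\mathcal D}\big|\av{A^j(\G(z)-(p(z)-A)^{-1})}\big|\prec\frac1n,\qquad j=0,1,2.
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:sep} at $g=g_0\pm\epsilon_0$ with $\epsilon_0$ small, exchanging $A$ and $B$ if $p_0=\infty$. It gives the same count at the two points $Z_n(g_0\pm\epsilon_0)$, so there is no eigenvalue between them.

Let $\mathcal D$ be a smaller disc such that $Z^{-1}$ has no zero on its boundary. By the maximum principle and a grid, it suffices to prove the estimate uniformly for each $z\in\partial\mathcal D$ with $|\im z|\ge n^{-2}$. Write $\mathbf B=UBU^*$, and define
\[
\bar g=\E\av\G,\qquad \bar p=z-\frac{\E\av{\mathbf B\G}}{\bar g},\qquad \bar q=z-\frac{\E\av{A\G}}{\bar g}.
\]
Then $\bar p+\bar q-1/\bar g=z$. By asymptotic freeness and subordination \cite{AGZ,Biane98}, these three numbers converge to $G_{\mu\boxplus\nu}(z)$, $\omega_1(z)$ and $\omega_2(z)$. The convergence is uniform, because the gap makes the expectations uniformly Lipschitz in $z$.

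With overwhelming probability, $\G$ coincides with a Lipschitz function of $X$. Concentration on the group \cite[Section 4.4]{AGZ} shows that $\av{D\G}$ and $\av{\mathbf B\G D}$ differ from their means by $O_\prec(1/n)$, for bounded deterministic $D$. Rotating $\mathbf B$ and using \eqref{eq:contract} gives
\[
\E\big[\av\G\av{\mathbf B\G D}-\av{\mathbf B\G}\av{\G D}\big]=O(1/n).
\]
We factorize the expectations and insert $\mathbf B\G=(z-A)\G-1$. This yields
\[
\E\av{D(\bar p-A)\G}=\av D+O_\prec(1/n).
\]
With $D=A^j(\bar p-A)^{-1}$ we obtain $\E\av{A^j\G}=\av{A^j(\bar p-A)^{-1}}+O_\prec(1/n)$. In particular $\bar g=G_A(\bar p)+O_\prec(1/n)$, and by symmetry $\bar g=G_B(\bar q)+O_\prec(1/n)$. Hence $Z_n(\bar g)=z+O_\prec(1/n)$. Since $Z'(g_0)\neq0$, it follows that $\bar p=p(z)+O_\prec(1/n)$, which completes the proof.
\end{proof}

\subsection{Construction of the Gaussian model}

Let $k\in\{2,3\}$ and $m=k+1$. By Proposition \ref{prop:macro}, after exchanging $A$ and $B$ if necessary, $\supp\nu$ has more than $m/2$ points. Put $p_n=G_A^{-1}(g_n)$ and $q_n=G_B^{-1}(g_n)$. The triple $(p_n,q_n,E_n)$ is admissible and satisfies \eqref{eq:bounded}. Let $\phi_n$ and $\phi$ be the maps \eqref{eq:phi} with poles $q_n$ and $q_0$. Fix a compact neighborhood $\Sigma\subset\R$ of $\supp\nu$ that does not contain $q_0$.

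\begin{lemma}\label{lem:match}
For every sufficiently small fixed $t>0$ there are deterministic diagonal matrices $B'$, with spectrum in $\Sigma$, such that $\tilde\nu_n=\mu_{B'}\boxplus\sigma_t$ satisfies
\begin{equation}\label{eq:match}
\int\phi_n^j\,d\tilde\nu_n=\av{\phi_n(B)^j}+O(1/n),\qquad j=1,\dots,m.
\end{equation}
No limit point of $\mu_{B'}$ is a point mass. If $\widetilde Z_n$ is defined by \eqref{eq:Z} for the pair $\mu_A,\tilde\nu_n$, then
\begin{equation}\label{eq:jets}
\widetilde Z_n^{(j)}(g_n)=Z_n^{(j)}(g_n)+O(1/n),\qquad j=0,\dots,k.
\end{equation}
\end{lemma}

\begin{proof}
The vector $v=\int(\phi,\dots,\phi^m)\,d\nu$ is interior to the convex hull of $(\phi,\dots,\phi^m)(\Sigma)$. Otherwise there would be a nonzero polynomial of degree at most $m$ that is nonnegative on $\phi(\Sigma)$ and vanishes on $\phi(\supp\nu)$. It would have more than $m/2$ double zeros, which is impossible.

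Choosing a small simplex around $v$, we find probability measures $\nu_w$ on a fixed finite subset of $\Sigma$, depending affinely on $w$ in a small closed ball of $\R^m$, whose moment vectors $v+w$ are again interior. None of them is a point mass. The vector
\[
\int(\phi_n,\dots,\phi_n^m)\,d(\nu_w\boxplus\sigma_t)-\int(\phi_n,\dots,\phi_n^m)\,d\mu_B
\]
is continuous in $w$ and equals $w+O(\sqrt t)+o(1)$. For small $t$ and large $n$ it has a zero $w_n$, by Brouwer's theorem. Round the weights of $\nu_{w_n}$ to multiples of $1/n$ to obtain $\mu_{B'}$. Free convolution does not increase the Kolmogorov distance \cite{BV}, so \eqref{eq:match} follows.

If $q_0$ is finite, \eqref{eq:match} says that $G_{\tilde\nu_n}$ and $G_B$ have the same derivatives of order $0,\dots,k$ at $q_n$, up to $O(1/n)$. This gives \eqref{eq:jets}.

If $q_0=\infty$, let $\varrho$ be either $\mu_B$ or $\tilde\nu_n$. The function $h_\varrho(\omega)=\omega-1/G_\varrho(\omega)$ is characterized by $\int\frac{h_\varrho-y}{\omega-y}\,d\varrho(y)=0$, a relation that is invariant under M\"obius maps. In the local coordinate $u=1/\phi_n(\omega)$ we therefore have
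\[
\phi_n(h_\varrho)=\int\frac{\phi_n\,d\varrho}{1-u\phi_n}\Big/\int\frac{d\varrho}{1-u\phi_n}.
\]
So the Taylor coefficients of $h_\varrho$ at $u=0$, up to order $k$, are smooth functions of the first $m$ moments, uniformly in $n$. The same is then true for $G_\varrho=1/(\omega-h_\varrho)$ and for $G_\varrho^{-1}-1/g=h_\varrho\circ G_\varrho^{-1}$. This gives \eqref{eq:jets} again.
\end{proof}

\subsection{Conclusion of the proof}

Fix a small $t$, and let $\widetilde B=B'+\sqrt t\,W$ with $W$ independent of $U$. By \eqref{eq:global} and \eqref{eq:match}, it matches $m$ moments of $B$ at $q_n$. We have
\[
\widetilde X=Y+\sqrt t\,UWU^*,\qquad Y=A+UB'U^*,
\]
and $UWU^*$ is a copy of $W$ that is independent of $Y$. It suffices to prove the theorem along subsequences, so we may assume that $\mu_{B'}\to\nu'$.

The equation $G_{\tilde\nu_n}(\omega)=G_{B'}(\omega-tG_{\tilde\nu_n}(\omega))$ of \cite{Biane97} shows that $G_{\tilde\nu_n}^{-1}(g)-tg$ is a local inverse of $G_{B'}$. Its values are near $q_0-tg_0$, which lies outside $\Sigma$ when $t$ is small. The function \eqref{eq:Z} for the pair $A,B'$ is therefore $\widetilde Z_n(g)-tg$. By \eqref{eq:jets}, its limit has value $\zeta_0=E-tg_0$ and derivative $-t<0$ at $g_0$. The inverse of this limit maps a half disc in $\C^+$ into $\C^-$, so it equals $G_{\mu\boxplus\nu'}$ by uniqueness in \eqref{eq:sub}. Thus Lemma \ref{lem:gap} applies to $Y$ at $\zeta_0$.

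Consequently, with overwhelming probability $Y$ has no eigenvalue near $\zeta_0$, and
\[
\widehat Z_n(g)=G_Y^{-1}(g)+tg=\widetilde Z_n(g)+O_\prec(1/n)
\]
uniformly near $g_0$. Together with Cauchy's estimates and \eqref{eq:jets}, this gives
\begin{equation}\label{eq:close}
|\hat g_n-g_n|+|\widehat E_n-E_n|+|\widehat Z_n'(\hat g_n)-Z_n'(g_n)|\prec1/n .
\end{equation}
These errors are negligible on the scales of \eqref{eq:scaled} and \eqref{eq:alpha}. Theorem \ref{thm:known}(a) therefore applies to every sequence of realizations of $Y$ taken from an event of overwhelming probability, with the same limit, and hence uniformly on that event. The complement contributes $O(n^{-D})$ to every correlation measure. So Theorem \ref{thm:main} holds for $\widetilde X$.

It remains to check \eqref{eq:input}. Let $z_0=E_n+in^\epsilon\eta$. By \eqref{eq:root}, \eqref{eq:close} and \eqref{eq:jets},
\[
z_0-t\widehat G(z_0)=\widetilde Z_n(g_n)-tg_n+O_\prec(n^\epsilon\psi).
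\]
Theorem \ref{thm:known}(b), applied conditionally on $Y$, and Lemma \ref{lem:gap} give
\[
\av{A^j\widetilde\G(z_0)}=\av{A^j(p_n-A)^{-1}}+O_\prec(n^\epsilon\psi),\qquad j=0,1,2.
\]
By \eqref{eq:move}, the same holds at $E_n+i\eta$ with error $O_\prec(n^{2\epsilon}\psi)$. Since $\epsilon$ is arbitrary, this is \eqref{eq:input}.

As $k/(k+1)<m/(m+1)$, Theorem \ref{thm:four} applies. Taking $\chi(u)=e^{iu}$ transfers convergence in distribution from $\widetilde X$ to $X$. Taking $\chi(u)=u^r$ and polarizing in $\varphi$ transfers all mixed moments of linear statistics, and hence the correlation functions. This proves Theorem \ref{thm:main}. \qed

\appendix
\section{Unitary ensembles with a singular point}\label{app}

Let $A$ be taken from a unitary ensemble with real analytic potential, and let $x^*$ be a singular interior or edge point, as in \cite[Theorem 1.8]{CKLW}. The local scale $\eta_n$ is a multiple of $n^{-\gamma}$, with $\gamma\le1/3$ at an interior point and $\gamma\le2/7$ at an edge. We verify Assumption \ref{ass:sing}. The norm bound and the convergence of $\mu_A$ are standard. Part (a) follows from the order of vanishing of the density, and part (c) from \cite[Proposition 1.7]{CKLW}.

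For part (b), let $z_n=x^*+i\eta_n$, and let $\mathsf Y$ solve the Riemann--Hilbert problem for the orthogonal polynomials. Then $\E\Tr(z-A)^{-1}=[\mathsf Y^{-1}\mathsf Y']_{11}(z)$, since both sides have the same jump across $\R$ and vanish at infinity. The analysis of \cite{DKMVZ}, summarized in \cite[Appendix B]{CKLW}, shows that on a disc around $z_n$ of radius comparable to $\eta_n$,
\[
\mathsf Y(z)=C_n\,\mathsf N(z)\begin{pmatrix}e^{n\mathsf g(z)}&0\\0&e^{-n\mathsf g(z)}\end{pmatrix}C_n^{-1}.
\]
Here $\mathsf g'=G_\mu$, the matrix $C_n$ is constant and diagonal, and $\mathsf N$ is analytic with determinant one. Moreover $\mathsf N=O(1)$ at an interior point and $\mathsf N=O(n^{\gamma/2})$ at an edge. By Cauchy's estimate, $\E G_A(z_n)-G_\mu(z_n)$ is $O(n^{\gamma-1})$ in the first case and $O(n^{2\gamma-1})$ in the second. Both are $o(\eta_n)$. Dominated convergence gives $G_\mu(z_n)=g_0-i\eta_n/\tcr+o(\eta_n)$. Finally, the eigenvalues are determinantal with a Hermitian kernel, so
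\[
\operatorname{Var}G_A(z_n)\le\frac1n\,\E\av{|z_n-A|^{-2}}=\frac{|\im\E G_A(z_n)|}{n\eta_n}=O(1/n)=o(\eta_n^2).
\]
This proves (b).

\end{document}
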